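\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\lam}{\lambda}
\newcommand{\cS}{\mathcal S}

\title[Composite waves of arbitrary strength]{Time-asymptotic stability of composite waves of arbitrary strength for barotropic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the superposition of a rarefaction and a viscous shock is time-asymptotically stable for the one-dimensional barotropic Navier--Stokes equations, whatever the strengths of the two waves. Kang, Vasseur and Wang proved this for weak waves. The result covers every Riemann pattern without vacuum, general convex pressures and general positive viscosities. The waves are initially well separated. The perturbation has to be small only in $L^2$, is subject to no mass condition, and tends to zero in $H^1$ after a shift of each shock. For the $\gamma$-law with constant viscosity, we also allow perturbations of any size that start far enough from the shock. The proof combines the relative entropy outside the shock layer with an energy for two fluxes that vanish on every translate of the profile.
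\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the barotropic Navier--Stokes system in Lagrangian mass coordinates,
\begin{equation}\label{NS}
v_t-u_x=0,\qquad u_t+p(v)_x=\Big(\mu(v)\frac{u_x}{v}\Big)_x,\qquad x\in\R,
\end{equation}
for the specific volume $v>0$ and the velocity $u$. We assume that
\[
p,\mu\in C^\infty(0,\infty),\qquad p'<0<p'',\qquad \mu>0,
\]
the main example being $p(v)=v^{-\gamma}$, $\mu=1$. We write $U=(v,u)$, and prescribe limits $U_\pm$ as $x\to\pm\infty$.

\medskip\noindent{\bf Riemann solutions and their viscous counterparts:}
The inviscid system has the characteristic speeds $\pm\lam(v)$, where $\lam=\sqrt{-p'}$ is decreasing. The reflection $(v,u)(t,x)\mapsto(v,-u)(t,-x)$ preserves \eqref{NS} and exchanges the two families. We therefore describe only 2-waves, and obtain every object attached to a 1-wave by reflection.

A state $U_m$ is joined to $U_+$ by a \emph{2-rarefaction} if $v_+\le v_m$ and $u_+=u_m-\int_{v_m}^{v_+}\lam$. This includes $U_m=U_+$. In that case $W_2(t,x)=(v^r,u^r)(x/t)$ denotes the centered fan: $\lam(v^r)$ is the point of $[\lam(v_m),\lam(v_+)]$ closest to $x/t$, and $u^r=u_m-\int_{v_m}^{v^r}\lam$.

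The two states are joined by a \emph{2-shock} if
\[
v_m<v_+,\qquad u_+-u_m=-\s_2(v_+-v_m),\qquad \s_2=\sqrt{\frac{p(v_m)-p(v_+)}{v_+-v_m}}.
\]
In that case $W_2(t,x)=(V,u^S)(x-\s_2t)$ denotes the traveling wave of \eqref{NS} from $U_m$ to $U_+$, normalized by $\lam(V(0))=\s_2$.

Every Riemann solution without vacuum consists of a 1-wave from $U_-$ to some $U_m$ and a 2-wave from $U_m$ to $U_+$. Let $\cS\subset\{1,2\}$ be the set of indices of the shocks. For $y=(y_1,y_2)$, the composite wave is
\[
W(t,x;y):=W_1(t,x-y_1)+W_2(t,x-y_2)-U_m .
\]

\medskip\noindent{\bf Previous time-asymptotic results:}
The stability of viscous shocks under perturbations of zero mass goes back to Matsumura--Nishihara \cite{MN85} and Goodman \cite{G}, who used anti-derivatives. Within that method, the restriction on the shock strength was removed by Matsumura--Wang \cite{MW} for certain viscosities, and by Vasseur--Yao \cite{VY} and He--Huang \cite{HH} in general. Chang \cite{Ch} considered two separated strong shocks. Mascia--Zumbrun \cite{MZ} derived the nonlinear stability of a large shock under localized perturbations from its spectral stability. Rarefactions of any strength were treated by direct energy estimates in \cite{MN86,MN92,NYZ}.

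The superposition of a rarefaction and a shock was posed as a problem in \cite{MN86,MN92}. Kang--Vasseur--Wang \cite{KVW} solved it for two weak waves and small $H^1$ perturbations, using the $a$-contraction method of Kang--Vasseur \cite{KV}. This approach has since been applied to the Navier--Stokes--Fourier system \cite{KVW2}, and decay rates for weak waves are given in \cite{Chen,HHLX}. Strong rarefactions are allowed, for related models, in \cite{HKLO,HK}. Zhang--Zhao \cite{ZZ} allow large perturbations of a shock whose strength is small in terms of the data, and announce the same for composite waves.

In all the results known to us that combine a shock with a rarefaction of another family, the shock is weak. The $a$-contraction argument approximates the layer by a Burgers profile, and the contraction property can fail for large viscous shocks \cite{BC}.

\medskip\noindent{\bf Waves of arbitrary strength:}
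Our main theorem places no condition on the strengths. Strong solutions are defined in Section \ref{sec-pre}.

\begin{theorem}\label{thm1}
Let $U_-,U_m,U_+$ be any three states joined by a 1-wave and a 2-wave, and let $K\subset(0,\infty)$ be compact. There exist $\eps_0,T_0,C_0>0$ with the following property. Let $t_0\ge T_0$ and $y_1\le0\le y_2$, and let $U_0=(v_0,u_0)$ satisfy
\[
U_0-W(t_0,\cdot\,;y)\in H^1(\R),\quad v_0(\R)\subset K,\quad
\eps:=\|U_0-W(t_0,\cdot\,;y)\|_{L^2}\le\eps_0 .
\]
Then \eqref{NS} has a unique strong solution on $[t_0,\infty)$ with $U(t_0)=U_0$, and $v$ stays in a compact subset of $(0,\infty)$. There is a $C^1$ shift $X=(X_1,X_2)$, with $X(t_0)=y$ and $X_i$ constant for $i\notin\cS$, such that
\begin{equation}\label{stab}
\sup_{t\ge t_0}\|U(t)-W(t,\cdot\,;X(t))\|_{L^2}+\|\dot X\|_{L^2(t_0,\infty)}\le C_0\big(\eps+t_0^{-1/8}\big),
\end{equation}
and
\begin{equation}\label{conv}
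\lim_{t\to\infty}\|U(t)-W(t,\cdot\,;X(t))\|_{H^1}=0,\qquad \lim_{t\to\infty}|\dot X(t)|=0 .
\end{equation}
\end{theorem}

\begin{remark}
The wave of \cite[Theorem 1.1]{KVW} is the case $\cS=\{2\}$. Besides the smallness of both strengths, Theorem \ref{thm1} removes the smallness of the derivatives and of the oscillation of the perturbation. It also improves uniform convergence to convergence in $H^1$.
\end{remark}

\begin{remark}
Since \eqref{NS} is autonomous, $t_0$ only describes the datum: the fans have opened and the waves have separated. Our constants depend on the waves. In \cite{KVW} they are uniform as the strengths tend to zero, and no separation is needed. We do not recover these two features of the weak case.
\end{remark}

In the setting of \cite{KVW}, smallness is needed only near the shock. Call a continuous function $A_0=(v,u)$ a \emph{connection} from $U_a$ to $U_b$ if $\inf v>0$, $A_0-U_a\in H^1(-\infty,0)$ and $A_0-U_b\in H^1(0,\infty)$.

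\begin{theorem}\label{thm2}
Let $p(v)=v^{-\gamma}$ with $\gamma\ge1$, and $\mu=1$. Let $W_1$ be a rarefaction and $W_2$ a shock, of any strengths. Let $A_0$ be any connection from $U_-$ to $U_m$, and $B_0$ any connection from $U_+$ to $U_+$. There exist $\ell_0,\eps_*>0$ such that, if $\ell\ge\ell_0$ and
\[
\big\|U_0-W_2(0,\cdot)-\big(A_0(\cdot+\ell)-U_m\big)-\big(B_0(\cdot-\ell)-U_+\big)\big\|_{H^1}\le\eps_*,
\]
then the strong solution with $U(0)=U_0$ is global, and \eqref{conv} holds for a $C^1$ shift $X=(0,X_2)$.
\end{theorem}

\begin{remark}
One expects \eqref{conv} for every connection from $U_-$ to $U_+$. We do not prove this. The case left open is that of a perturbation which is large in $L^2$ and lies on or near a strong shock layer.
\end{remark}

\medskip\noindent{\bf The flux variables:}
Let $g'(v)=\mu(v)/v$, and let $h=u-g(v)_x$ be the effective velocity, as in \cite{VY,KV,KVW}. For a 2-shock of speed $\s$, set
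\begin{equation}\label{mn}
m:=\s(v-v_m)+u-u_m,\qquad n:=\s(h-u_m)-\big(p(v)-p(v_m)\big).
\end{equation}
Up to sign, these are the fluxes of $v$ and $h$ in the frame of the shock. They vanish on every translate of the profile, and any solution of \eqref{NS} satisfies exactly
\[
m_t-n_x=(g'(v)m_x)_x,\qquad n_t-\lam(v)^2m_x=0 .
\]
This has the form of the linearized system for the anti-derivatives in \cite{VY,HH}. We borrow the energy used there, whose weight goes back to \cite{MN85}, and consider $m^2+n^2/\lam(V)^2$. It is dissipated in the layer for every shock strength.

Unlike anti-derivatives, $m$ and $n$ are local quantities, so their energy can be cut off. Outside a large neighborhood of the shock we replace it by a constant multiple of the relative entropy, which is the functional suited to rarefactions. As in the $a$-contraction theory, the constant is different on the two sides. The main observation, Lemma \ref{lem-match}, is that the constants can be chosen so that both characteristic families lose energy in both transition zones.

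\medskip
Section \ref{sec-pre} collects identities and properties of the waves. Section \ref{sec-set} deduces Theorem \ref{thm1} from an a priori estimate, Proposition \ref{prop-ap}, which is proved in Sections \ref{sec-flux} and \ref{sec-proof}. Section \ref{sec-large} proves Theorem \ref{thm2}.

\section{Preliminaries}\label{sec-pre}

We write $\|\cdot\|$ for the norm of $L^2(\R)$ and $\int$ for the integral in $x$ over $\R$. The positive constants $c,C$ may depend on $p$, $\mu$, the waves, and a compact set containing the volumes under consideration. We write $\sim$ for comparability up to such constants.

Fix a smooth $\underline U(x)$ with positive volume, equal to $U_\pm$ for $\pm x\ge1$. A pair $U$ is \emph{regular} if, on compact time intervals,
\[
U-\underline U\in C_tH^1,\qquad v_t,\,u_x\in L^2_tH^1,\qquad u_t\in L^2_tL^2,\qquad \inf v>0 .
\]
A \emph{strong solution} is a regular solution.

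\subsection{Relative quantities}
Let $Q'=-p$, and put $Q(v|w)=Q(v)-Q(w)-Q'(w)(v-w)$, with the same notation for $p$. On compact sets, $Q(v|w)\sim p(v|w)\sim(v-w)^2$. We need the forced system
\begin{equation}\label{NSf}
v_t-u_x=f,\qquad u_t+p(v)_x=g(v)_{xt},
\end{equation}
which is \eqref{NS} when $f=0$. Let $U$ be a regular solution of \eqref{NSf}. Let $\wt U$ be any regular pair, with residuals
\[
R_1:=\wt v_t-\wt u_x,\qquad R_2:=\wt u_t+p(\wt v)_x-g(\wt v)_{xt}.
\]
Set
\begin{gather*}
(\phi,\psi):=U-\wt U,\quad P:=p(v)-p(\wt v),\quad \Theta:=g(v)-g(\wt v),\quad \omega:=\psi-\Theta_x,\\
\eta:=\tfrac12\psi^2+Q(v|\wt v),\qquad \eta^h:=\tfrac12\omega^2+Q(v|\wt v),\qquad N:=\|\phi\|_{H^1}+\|\psi\| .
\end{gather*}
Then
\begin{equation}\label{pert}
\phi_t=\psi_x+f-R_1,\qquad \psi_t+P_x=\Theta_{xt}-R_2,\qquad \omega_t+P_x=-R_2,
\end{equation}
and
\begin{equation}\label{der}
\begin{gathered}
\Theta_t=g'(v)(\psi_x+f-R_1)+(g'(v)-g'(\wt v))\wt v_t,\\
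\Theta_x=g'(v)\phi_x+O(|\wt v_x\phi|),\qquad P_x=-\lam(v)^2\phi_x+O(|\wt v_x\phi|).
\end{gathered}
\end{equation}
In particular $\int(\eta+\eta^h)\sim N^2$ when $\wt v_x$ is bounded.

For $\partial=\partial_t$ or $\partial_x$ we have
\begin{equation}\label{dQ}
\partial Q(v|\wt v)=-P\,\partial\phi-p(v|\wt v)\,\partial\wt v .
\end{equation}
Together with \eqref{pert}, this gives, for any weight $b(t,x)$ bounded in $C^1$,
\begin{align}
\frac d{dt}\int b\eta&=\int\big[b_t\eta+b_x\psi(P-\Theta_t)\big]\notag\\
&\quad-\int b\big[\psi_x\Theta_t+\psi R_2+P(f-R_1)+\wt v_t\,p(v|\wt v)\big],\label{en}\\
\frac d{dt}\int\eta^h&=\int P_x\Theta_x-\int\big[\omega R_2+P(f-R_1)+\wt v_t\,p(v|\wt v)\big].\label{BD}
\end{align}

When $f=0$, we also have $\psi_t-(g'(v)\psi_x)_x=Z$, where
\[
Z:=-P_x-R_2+\big[(g'(v)-g'(\wt v))\wt v_t-g'(v)R_1\big]_x .
\]
Multiply by $-\psi_{xx}$ and use $\int|\phi_x\psi_x\psi_{xx}|\le C\|\phi_x\|\|\psi_x\|^{1/2}\|\psi_{xx}\|^{3/2}$. If $\wt v_x$ is bounded, we obtain
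\begin{equation}\label{high}
\frac d{dt}\|\psi_x\|^2\le C\|Z\|^2+C(1+\|\phi_x\|^4)\|\psi_x\|^2 .
\end{equation}

\subsection{Rarefaction wave}
We smooth a 2-rarefaction as in \cite{MN92}. Let $w_t+ww_x=0$ and $w(0,\cdot)=w_0$, where $w_0$ goes from $\lam(v_m)$ to $\lam(v_+)$ and $w_0'(x)$ is a constant multiple of $(1+x^2)^{-2}$. Define $U^R$ by $\lam(v^R)=w$ and $u^R=u_m-\int_{v_m}^{v^R}\lam$. It solves the inviscid system.

\begin{lemma}\label{lem-R}
For $t\ge1$:
\begin{enumerate}
\item $v^R_t=u^R_x=-\lam(v^R)v^R_x\in[0,C/t]$, and $|v^R_{xx}|+|v^R_{xt}|\le C|v^R_x|$;
\item $\|g(v^R)_{xt}\|\le Ct^{-9/8}$;
\item $|U^R-U_m|+|v^R_x|\le C(t+|x|)^{-3}$ for $x\le1$;
\item $\|U^R(t)-W_2(t)\|_{H^1}\le Ct^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $x=z+tw_0(z)$ we have
\[
w=w_0(z),\qquad w_x=\frac{w_0'}{1+tw_0'},\qquad w_{xx}=\frac{w_0''}{(1+tw_0')^3},
\]
and $|w_0''|\le C(w_0')^{5/4}$. This gives (1). Since $z\le x-\lam(v_m)t$, it also gives (3). Next, $\|w_x^2\|\le Ct^{-3/2}$ and
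\[
\|w_{xx}\|^2\le C\int_\R\frac{(w_0')^{5/2}}{(1+tw_0')^5}\,dz\le C\int_\R\min(t^{-5/2},|z|^{-10})\,dz\le Ct^{-9/4},
\]
which prove (2). Finally $x/t=w_0(z)+z/t$, so
\[
|w-\lam(v^r)|\le\min\big(|z|/t,\ C(1+|z|)^{-3}\big).
\]
Integrating the square against $dx=(1+tw_0')dz$ gives $\|w-\lam(v^r)\|^2\le C/t$. The $x$-derivatives of both waves are $O(1/t)$ and bounded in $L^1$, and (4) follows.
\end{proof}

\subsection{Viscous shock wave}
Write $\s=\s_2$. After one integration, the equations for the profile are
\begin{equation}\label{prof}
\begin{gathered}
u^S=u_m-\s(V-v_m),\qquad g(V)'=F(V),\\
F(v):=-\s(v-v_m)-\frac{p(v)-p(v_m)}{\s}.
\end{gathered}
\end{equation}
By convexity, $F>0$ on $(v_m,v_+)$ and
\begin{equation}\label{lax}
\lam(v_+)<\s<\lam(v_m).
\end{equation}
As $F'=(\lam^2-\s^2)/\s$, the zeros $v_m,v_+$ of $F$ are simple. Hence the profile exists for every strength, and there are $k_\pm>0$ such that
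\begin{equation}\label{tail}
V'(\xi)\sim F(V(\xi))\sim e^{-k_\pm|\xi|}\quad(\pm\xi\ge0),\qquad |V''|\le CV'.
\end{equation}
For any pair $(v,u)$, the variables \eqref{mn} satisfy
\begin{equation}\label{ode}
g(v)_x-F(v)=m-n/\s .
\end{equation}
Thus \eqref{prof} says that $m=n=0$ on the profile.

\section{Set-up of the problem, and proof of Theorem \ref{thm1}}\label{sec-set}

\subsection{Construction of the approximate composite wave}
Let $t_0\ge1$. A $C^1$ shift $X$ on $[t_0,T]$ is \emph{admissible} if $X_1(t_0)\le0\le X_2(t_0)$, if $|\dot X_i|\le|\s_i|/2$ for $i\in\cS$, and if $X_i$ is constant for $i\notin\cS$. A 2-shock is then located at
\begin{equation}\label{pos}
\s_2t+X_2(t)\ge\s_2t/2 .
\end{equation}
Let $\wt W_i=W_i$ for $i\in\cS$, and let $\wt W_i$ be the smooth rarefaction otherwise. Fix a smooth nondecreasing $\zeta$, equal to $0$ for $x\le-1$ and to $1$ for $x\ge1$. We define
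\begin{equation}\label{ref}
\wt U(t,x):=(1-\zeta(x))\wt W_1(t,x-X_1(t))+\zeta(x)\wt W_2(t,x-X_2(t)).
\end{equation}
Then $\wt v$ takes values in the smallest interval $K_0$ containing $v_-,v_m,v_+$. Put
\begin{gather*}
I_1=(-\infty,-1),\qquad I_0=[-1,1],\qquad I_2=(1,\infty),\\
\varpi:=|\wt v_x|+|\wt v_t|+|\wt v_{xt}|+|\wt u_x| .
\end{gather*}

\begin{lemma}\label{lem-ref}
The following hold uniformly for admissible shifts.
\begin{enumerate}
\item On $I_1\cup I_2$, $\varpi\le C|\wt v_x|$. Moreover, $\varpi$ is bounded in $L^1(\R)\cap L^\infty(\R)$.
\item On $I_i$ with $i\in\cS$, $|R_1|+|\partial_xR_1|+|R_2|\le C|\dot X_i||\wt v_x|$.
\item On $I_i$ with $i\in\{1,2\}\setminus\cS$, we have $\wt v_t=\lam(\wt v)|\wt v_x|\le C/t$, $R_1=0$ and $\|R_2\|_{L^2(I_i)}\le Ct^{-9/8}$.
\item On $I_0$, $\varpi+|R_1|+|\partial_xR_1|+|R_2|\le Ct^{-3}$.
\item $\|\wt U(t)-W(t,\cdot\,;X(t))\|_{H^1}\le Ct^{-1/2}$.
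\end{enumerate}
\end{lemma}

\begin{proof}
On $I_2$, $\wt U$ is the shifted wave $\wt W_2$. For a shock this gives $R_1=-\dot X_2V'$ and $R_2=-\dot X_2\,p(V)'/\s_2$. For a rarefaction it gives $R_1=0$ and $R_2=-g(\wt v)_{xt}$. For $x\le1$, the shifted wave $\wt W_2-U_m$ and the derivatives that occur above are $O((t+|x|)^{-3})$, by Lemma \ref{lem-R}, or by \eqref{tail} and \eqref{pos}. All the claims follow from these facts, their reflections, and Lemma \ref{lem-R}.
\end{proof}

\subsection{Estimates on bounded time intervals}
We use the classical local theory (see \cite{Solo} and \cite[Proposition 3.1]{KVW}). If $U_0-\underline U\in H^1$ and $\inf v_0>0$, then \eqref{NS} has a unique strong solution for a time that depends only on bounds for these two quantities.

A solution can be continued as long as $v$ stays in a compact subset of $(0,\infty)$. To see this, take $\wt U=\underline U$. Then \eqref{en}, \eqref{BD} and Gronwall's lemma bound $N$ on bounded time intervals, and \eqref{high} bounds $\|\psi_x\|$.

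The next lemma shows that a perturbation of $v$ which is small in $L^2$ becomes small in $L^\infty$. It uses the well-known damping of density oscillations along particle paths (see \cite{Hoff}).

\begin{lemma}\label{lem-fin}
Let $K\subset(0,\infty)$ be a compact interval. There are a compact interval $K'\subset(0,\infty)$ and $c_K>0$ such that, for all $\tau,M>0$, the following holds with some $\bar\eps_0,\bar C>0$.

Let $\wt U$ be any regular pair on $[t_0,t_0+\tau]$ with $\wt v\in K$ and $\|\wt v_t\|_{L^2_tL^\infty}\le M$. Assume either that $\mu$ is constant, or that $p(\wt v)-g(\wt v)_t\in p(K)$. Let $U_0-\wt U(t_0)\in H^1$, $v_0\in K$, and
\[
\bar\eps:=\|U_0-\wt U(t_0)\|+\|(R_1,R_2)\|_{L^2_tL^2}\le\bar\eps_0 .
\]
Then the solution of \eqref{NS} with $U(t_0)=U_0$ exists on $[t_0,t_0+\tau]$, and
\[
v\in K',\qquad\|(\phi,\psi)\|\le\bar C\bar\eps,\qquad
\|\Theta(t)\|_{L^\infty}\le|g(K)|e^{-c_K(t-t_0)}+\bar C\bar\eps,
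\]
where $|g(K)|$ is the length of $g(K)$.
\end{lemma}

\begin{proof}
Let $K'$ contain $K$ in its interior. If $\mu$ is constant, then $g$ is onto $\R$, and we also require $g(K')$ to contain the $(|g(K)|+1)$-neighborhood of $g(K)$.

As long as $v\in K'$, \eqref{der} and \eqref{en} with $b=1$ give
\[
\frac d{dt}\int\eta\le C(1+\|\wt v_t\|_{L^\infty}^2)\int\eta+C\|(R_1,R_2)\|^2 .
\]
Hence $\|(\phi,\psi)\|\le\bar C\bar\eps$. Let $\vartheta:=\Theta-\Theta(t_0)-\int_{t_0}^tP\,ds$. By \eqref{pert}, $\vartheta_x=\psi-\psi(t_0)+\int_{t_0}^tR_2\,ds$. Therefore
\[
\vartheta_*:=\sup|\vartheta|\le\sup_t\|\vartheta\|_{H^1}\le\bar C\bar\eps .
\]
Now $(\Theta-\vartheta)_t=P=-A\Theta$, where $A(t,x)\ge c_K:=\min_{K'}\lam^2/g'$. Solving this equation for fixed $x$ gives
\[
|\Theta(t,x)|\le e^{-c_K(t-t_0)}|\Theta(t_0,x)|+2\vartheta_* .
\]
If $\mu$ is constant and $\bar\eps_0$ is small, this keeps $v$ away from the endpoints of $K'$.

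In the other case, $(g(v)-\vartheta)_t=p(v)-(p(\wt v)-g(\wt v)_t)$. The right side is negative where $v>\max K$ and positive where $v<\min K$. So $g(v)$ stays within $2\vartheta_*$ of $g(K)$, and again $v$ stays away from the endpoints of $K'$. The continuation criterion completes the proof.
\end{proof}

\subsection{Construction of the shift}
Fix $\rho\in C_c^\infty(1,2)$ with $\rho\ge0$ and $\int\rho=1$. For a 2-shock, we require
\begin{equation}\label{shift}
\dot X_2(t)=-\int_\R\rho(\xi)\big[v(t,\xi+\s_2t+X_2(t))-V(\xi)\big]\,d\xi .
\end{equation}
For a 1-shock we use the reflected equation. If $v$ is bounded and continuous, the right side is continuous in $t$ and Lipschitz in $X_2$, so the initial value problem has a unique $C^1$ solution. For an admissible shift,
\begin{equation}\label{Xb}
|\dot X_i|\le\|\phi\|_{L^\infty}\le N .
\end{equation}

\subsection{A priori estimates}
From now until the end of Section \ref{sec-proof}, $\wt U$ is given by \eqref{ref} with an admissible shift. Define
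\begin{gather*}
G^S:=\sum_{i\in\cS}\int_{I_i}|\wt v_x|(\phi^2+\psi^2),\qquad
G^R:=\sum_{i\in\{1,2\}\setminus\cS}\int_{I_i}|\wt v_x|\phi^2,\\
D:=\|\phi_x\|^2+\|\psi_x\|^2+G^R+G^S+|\dot X|^2,\qquad \delta(t):=\|f(t)\|+t^{-9/8}.
\end{gather*}
The unweighted entropies control everything except the shock layers, and for this no smallness is needed.

\begin{lemma}\label{lem-un}
If $U$ is a regular solution of \eqref{NSf} and $v$ stays in a compact subset of $(0,\infty)$, then
\begin{multline*}
\frac d{dt}\int(\eta+\eta^h)+c\big(\|\phi_x\|^2+\|\psi_x\|^2+G^R\big)\\
\le C\big(G^S+|\dot X|^2\big)+C\delta(N+\delta)+Ct^{-2}N^2 .
\end{multline*}
\end{lemma}

\begin{proof}
Add \eqref{en} with $b=1$ to \eqref{BD}. By \eqref{der},
\[
P_x\Theta_x-\psi_x\Theta_t\le-c(\phi_x^2+\psi_x^2)+C(f^2+R_1^2+\varpi^2\phi^2).
\]
We apply Lemma \ref{lem-ref}. On the half-line of a shock, the terms that are linear in $R_1,R_2$ contribute at most
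\[
C|\dot X|\int_{I_i}|\wt v_x|(|\phi|+|\psi|+|\phi_x|)\le\frac c4\|\phi_x\|^2+C(G^S+|\dot X|^2).
\]
The terms $R_1^2$, $\varpi^2\phi^2$ and $\wt v_tp(v|\wt v)$ contribute at most $C(G^S+|\dot X|^2)$ there. On the half-line of a rarefaction, $-\wt v_tp(v|\wt v)\le-c|\wt v_x|\phi^2$. The other terms on that half-line, those on $I_0$, and those containing $f$ are bounded by $C\delta(N+\delta)+Ct^{-2}N^2$.
\end{proof}

The key estimate removes $G^S+|\dot X|^2$ from the right side.

\begin{proposition}\label{prop-ap}
There exist $\eps_1,T_1,c,C>0$, depending only on $p$, $\mu$ and the waves, with the following property. Let $T_1\le t_0\le t_1<T$, and let $X$ be admissible on $[t_0,T]$. Suppose that on $[t_1,T]$ the pair $U$ is a regular solution of \eqref{NSf}, the shifts of the shocks satisfy \eqref{shift}, and $N\le\eps_1$. Then there is an absolutely continuous function $\mathcal E$ on $[t_1,T]$ such that
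\[
cN^2\le\mathcal E\le CN^2,\qquad \mathcal E'+cD\le C\delta(N+\delta).
\]
\end{proposition}

We assume this proposition for the rest of the section.

\subsection{Global in time estimates}\label{ssec-glob}
Fix compact intervals $K_1,K_2\subset(0,\infty)$ with $K_0\subset\operatorname{int}K_1$ and $K_1\subset\operatorname{int}K_2$. Decrease $\eps_1$ so that $\eps_1\le|\s_i|/4$ for $i\in\cS$, and so that $K_1$ contains the $\eps_1$-neighborhood of $K_0$. Let $\eps_2>0$ be a small constant, independent of $K$, to be fixed below. We may assume that $K$ is an interval containing $K_1$.

\medskip\noindent$\bullet$ {\bf The initial layer.}
Choose $\tau>0$ with $|g(K)|e^{-c_K\tau}\le\eps_2/2$. Put $t_1=t_0+\tau$, and $X=y$ on $[t_0,t_1]$. On the half-line of a 2-shock, \eqref{prof} gives
\[
p(\wt v)-g(\wt v)_t=p(v_m)-\s_2^2(V-v_m)\in p(K_0),
\]
and likewise for a 1-shock. Elsewhere $g(\wt v)_t=O(1/t)$. So Lemma \ref{lem-fin} applies when $T_0$ is large and $\eps_0$ is small, and $\bar\eps\le\eps+Ct_0^{-1/2}$ by Lemma \ref{lem-ref}. The solution exists on $[t_0,t_1]$ and satisfies \eqref{stab} there. Moreover,
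\begin{equation}\label{t1}
\|\Theta(t_1)\|_{L^\infty}\le\eps_2,\qquad
\eps':=\|\Theta(t_1)\|+\|\psi(t_1)\|+t_0^{-1/8}\le C_K(\eps+t_0^{-1/8}).
\end{equation}

\medskip\noindent$\bullet$ {\bf Removing the rough part of the volume.}
The norm $\|\phi_x(t_1)\|$ may still be large. For $t\ge t_1$, define $v^\sharp$ and $r=g(v)-g(v^\sharp)$ by
\begin{equation}\label{r}
r_t=p(v)-p(v^\sharp),\qquad v^\sharp(t_1)=\wt v(t_1).
\end{equation}
This is an ordinary differential equation for $r$ in $H^1$, with a locally Lipschitz right side. It says that $g(v^\sharp)_t-p(v^\sharp)=g(v)_t-p(v)$. Hence $(v^\sharp,u)$ is a regular solution of \eqref{NSf}, with
\[
f=v^\sharp_t-u_x=\Big(\frac{g'(v)}{g'(v^\sharp)}-1\Big)u_x-\frac{r_t}{g'(v^\sharp)} .
\]
For $t\ge t_1$ we define the shifts by \eqref{shift}, with $v^\sharp$ in place of $v$. Then $\dot X(t_1)=0$, so $X$ is $C^1$. Quantities formed with $(v^\sharp,u)$ carry a $\sharp$. Note that $N^\sharp(t_1)=\|\psi(t_1)\|\le\eps'$.

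\medskip\noindent$\bullet$ {\bf Continuation.}
Take $\eps'<\eps_1$. Let $[t_1,T^*)$ be the maximal interval on which $U$, $r$ and $X$ exist, $X$ is admissible, and $N^\sharp\le\eps_1$. On this interval $v^\sharp\in K_1$. By \eqref{r}, $|r|$ is nonincreasing in $t$, so $|r|\le\eps_2$. Thus $v\in K_2$ if $\eps_2$ is small, and \eqref{r} then gives
\begin{equation}\label{rdec}
|r(t,x)|\le e^{-c(t-t_1)}|\Theta(t_1,x)| .
\end{equation}
Since $|f|\le C|r|(1+|\psi_x|)$, it follows that
\[
\delta\le t^{-9/8}+Ce^{-c(t-t_1)}\big(\eps'+\eps_2\sqrt{D^\sharp}\big).
\]
For $T<T^*$, let $H^2:=\sup_{[t_1,T]}(N^\sharp)^2+\int_{t_1}^TD^\sharp dt$. The norms of $\delta$ in $L^1(t_1,T)$ and $L^2(t_1,T)$ are at most $C(\eps'+\eps_2H)$. Proposition \ref{prop-ap} therefore yields
\[
H^2\le C\big(\eps'^2+\eps'H+\eps_2H^2\big),
\]
with $C$ independent of $K$, $T$ and $\eps_2$. We fix $\eps_2$ so that $C\eps_2\le1/2$, and get
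\begin{equation}\label{H}
H\le C\eps' .
\end{equation}
By \eqref{t1}, we can choose $\eps_0$ and $T_0$ so that $H\le\eps_1/2$.

Suppose that $T^*<\infty$. Since $v\in K_2$, the solution $U$ extends past $T^*$. So do $r$ and $X$, because $r=\Theta-\Theta^\sharp$ is bounded in $H^1$ and $v^\sharp\in K_1$. The bounds $N^\sharp\le\eps_1/2$ and \eqref{Xb} then contradict maximality. Hence $T^*=\infty$. The estimate \eqref{stab} follows from \eqref{t1}, \eqref{rdec}, \eqref{H} and Lemma \ref{lem-ref}(5).

\medskip\noindent$\bullet$ {\bf Return to the original volume.}
For $U$ itself, $G^S+|\dot X|^2\le C(D^\sharp+\|r\|^2)$ is integrable in time. Lemma \ref{lem-un} with $f=0$ and Gronwall's lemma give
\begin{equation}\label{fin}
\sup_{t\ge t_0}N<\infty,\qquad\int_{t_0}^\infty D\,dt<\infty .
\end{equation}

\subsection{Time-asymptotic behavior, and end of the proof of Theorem \ref{thm1}}
The next proposition requires no smallness. Its proof uses relative Riemann invariants, which also underlie the $L^4$ estimate of \cite{HHLX}. Here we truncate them at a small height.

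\begin{proposition}\label{prop-conv}
Let $U$ be a strong solution of \eqref{NS} on $[t_0,\infty)$, with $v$ in a compact subset of $(0,\infty)$. If $X$ is admissible and \eqref{fin} holds, then $\|(\phi,\psi)(t)\|_{H^1}\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Constants may now depend on the solution. The function $D_1:=D+t^{-9/8}$ is integrable. By \eqref{der} and Lemma \ref{lem-ref},
\[
\|(P_x,\Theta_t,R_1,R_2,Z)\|^2+\int\varpi\phi^2+\int(|\phi|+|\psi|)(|R_1|+|R_2|)\le CD_1 .
\]

\emph{Step 1: uniform convergence.} By \eqref{high}, the integrable function $\|\psi_x\|^2$ has derivative at most $CD_1$. So it is bounded and tends to $0$, and $\|\psi\|_{L^\infty}\to0$. Next, $\phi$ is bounded in $H^1$ and $\phi_t=\psi_x-R_1$ is bounded in $L^2$, so $t\mapsto\|\phi\|_{L^\infty}$ is uniformly continuous. Since $\|\phi\|_{L^\infty}^4\le CD$ is integrable, $\|\phi\|_{L^\infty}\to0$.

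\emph{Step 2: the velocity in the rarefactions.} Let $\wt v_i$ be the volume of the shifted wave $\wt W_i$, and let $k:=\sum_{i\in\{1,2\}\setminus\cS}(-1)^{i+1}\wt v_i$. Then $k$ is bounded, $0\le k_x\le\varpi+Ct^{-3}$ and $|k_t|\le Ck_x$. Also, $\varpi\le Ck_x$ on the half-line of each rarefaction. From \eqref{pert} and \eqref{dQ},
\begin{align*}
\frac d{dt}\int k\phi\psi
&=-\frac12\int k_x\psi^2+\int k_t\phi\psi+\int\big[k_x(\phi P+Q(v|\wt v))-k\wt v_xp(v|\wt v)\big]\\
&\quad-\int(k\phi)_x\Theta_t-\int k(\psi R_1+\phi R_2)\\
&\le-\frac14\int k_x\psi^2+CD_1 .
\end{align*}
As $\int k\phi\psi$ is bounded, $D_2:=D_1+\int\varpi\psi^2$ is integrable.

\emph{Step 3: convergence in $L^2$.} Let $z:=\psi+\int_{\wt v}^v\lam(s)\,ds$, which is bounded in $L^2\cap L^\infty$. Write $\lam=\lam(v)$ and $q=q(v):=\lam(v)^{-1/2}$. We have $z_x=\psi_x+\lam\phi_x+O(\varpi|\phi|)$, and \eqref{pert} gives
\[
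z_t-\lam z_x=\Theta_{xt}+O(\varpi|\phi|+|R_1|+|R_2|).
\]
Since $(\lam q)'=-\lam q'$, we also have
\[
q_t-(\lam q)_x=q'(v)(u_x+\lam v_x)=q'(v)z_x+O(\varpi).
\]
Fix $j\in C_c^\infty(\R)$ with $j(s)=s^2$ for $|s|\le1$. For $\theta>0$, let $j_\theta(s)=\theta^2j(s/\theta)$ and $J_\theta(s)=\int_0^sj_\theta$. Uniformly in $\theta$,
\[
|j_\theta''|\le C,\qquad|j_\theta'|\le C|s|,\qquad|j_\theta|\le Cs^2,\qquad|J_\theta|\le C|s|^3 .
\]
We compute $(qj_\theta(z))_t-(\lam qj_\theta(z))_x$ from the two equations above and integrate by parts:
\[
\frac d{dt}\int qj_\theta(z)=-\int(qj_\theta'(z))_x\Theta_t-\int q''(v)v_xJ_\theta(z)+O(D_2).
\]
The first term on the right is $O(D_2)$. So is the second, because
\[
\int|v_x||z|^3\le C\int\varpi z^2+C\|z\|^2\|z_x\|\|\phi_x\| .
\]
For fixed $\theta$, Step 1 shows that $j_\theta(z)=z^2$ for all large $t$. Hence, for every $T$,
\[
\limsup_{t\to\infty}\int qz^2\le\int qj_\theta(z)\Big|_{t=T}+C\int_T^\infty D_2\,dt,
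\]
with $C$ independent of $\theta$. Let $\theta\to0$, using dominated convergence, and then let $T\to\infty$. We find $\|z\|\to0$. By reflection, the same holds for $\psi-\int_{\wt v}^v\lam$. Thus $\|(\phi,\psi)\|\to0$.

\emph{Step 4: the derivative of the volume.} By \eqref{pert} and \eqref{der},
\[
\omega_t=\frac{\lam(v)^2}{g'(v)}(\psi-\omega)+O(\varpi|\phi|)-R_2 .
\]
So $\frac d{dt}\|\omega\|^2+c\|\omega\|^2\le C\|\psi\|^2+CD_1$, and $\|\omega\|\to0$. As $\Theta_x=\psi-\omega$, we conclude that $\|\phi_x\|\to0$.
\end{proof}

Proposition \ref{prop-conv} and Lemma \ref{lem-ref}(5) give the first limit in \eqref{conv}. The second follows from
\[
|\dot X_i|\le\|\phi^\sharp\|_{L^\infty}\le\|\phi\|_{L^\infty}+C\|r\|_{L^\infty}.
\]
Theorem \ref{thm1} is thus reduced to Proposition \ref{prop-ap}.

\section{Energy estimates for the flux variables}\label{sec-flux}

We work under the hypotheses of Proposition \ref{prop-ap} and consider a 2-shock. In this section we write $\s,X$ for $\s_2,X_2$, and $\xi=x-\s t-X(t)$. The profile, $\rho$ and the weights are evaluated at $\xi$. On $I_2$, where $\wt U$ is exactly the profile,
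\begin{equation}\label{mn2}
m=\s\phi+\psi,\qquad n=\s\omega-P .
\end{equation}

\subsection{Construction of the weight functions}
Let $L\ge2$ and $\chi(\xi)=\chi_0(\xi/L)$. Here $\chi_0$ is smooth, even, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $0<\nu\le1$, define
\begin{gather*}
a(\xi):=1+\nu\int_{-\infty}^\xi\rho,\qquad
b(\xi):=\begin{cases}1-\chi(\xi),&\xi\le0,\\ b_+(1-\chi(\xi)),&\xi\ge0,\end{cases}\\
b_+:=\frac{3(\s+\lam(v_+))^2}{\lam(v_+)^2}.
\end{gather*}
We fix $\nu$ first, then take $L$ large, then $\eps_1\le1$ small, and finally $T_1$ large. By \eqref{pos}, we may assume that $\{|\xi|\le2L\}\subset I_2$.

The constants $c,C$ do not depend on $L$ or $\eps_1$, while $C_L$ may depend on $L$. We write $\mathcal R$ for any quantity that satisfies
\begin{equation}\label{negl}
|\mathcal R|\le\big(CL^{-1}+C_L\eps_1\big)D+C_L\,\delta(N+\delta).
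\end{equation}

Since $V'\ge c$ on $[0,1]$, the fundamental theorem of calculus gives $\phi^2+\psi^2\le C(1+|\xi|)D$. With \eqref{tail}, \eqref{der} and \eqref{mn2}, this implies
\begin{align}
\int_{I_2\cap\{|\xi|\ge L\}}V'(\phi^2+\psi^2+\dot X^2)&\le CL^{-1}D,\label{far}\\
\int_{|\xi|\le2L}(\phi^2+\psi^2+m^2+n^2+m_x^2)&\le C_LD .\label{near}
\end{align}

\subsection{Dissipation in the shock layer}
Let $Y:=\int\rho\phi=-\dot X$, and set
\begin{gather*}
E:=\frac12\Big(m^2+\frac{n^2}{\lam(V)^2}\Big),\qquad
\mathcal L:=\int a\chi E+\frac\nu2Y^2,\\
G:=\int\chi m_x^2+\int\chi V'n^2+\int\rho m^2+Y^2 .
\end{gather*}

\begin{lemma}\label{lem-L}
There are $\nu,c>0$, independent of $L$, such that
\[
\mathcal L'\le-cG-\int a\chi'\big(\s E+mn+g'(v)mm_x\big)+\mathcal R .
\]
\end{lemma}

\begin{proof}
From \eqref{NSf} we have $h_t=-p(v)_x$ and $v_t+\s v_x=m_x+f$. Also,
\[
n+g'(v)(m_x+f)=\s(u-u_m)-(p(v)-p(v_m))+g(v)_t .
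\]
Therefore
\[
m_t=\big(n+g'(v)(m_x+f)\big)_x+\s f,\qquad n_t=\lam(v)^2(m_x+f).
\]
On functions of $\xi$, $\partial_t=-(\s+\dot X)\partial_\xi$. An integration by parts gives
\begin{align*}
\frac d{dt}\int a\chi E&=-\int a\chi g'(v)m_x^2-\frac\s2\int a\chi\big(\lam(V)^{-2}\big)'n^2\\
&\quad-\int(a\chi)'\big(\s E+mn+g'(v)mm_x\big)+B,
\end{align*}
where
\begin{align*}
B&=\int a\chi\Big(\frac{\lam(v)^2}{\lam(V)^2}-1\Big)nm_x
-\dot X\int\Big[(a\chi)'E+\frac{a\chi}2\big(\lam(V)^{-2}\big)'n^2\Big]\\
&\quad+\int f\Big[a\chi\Big(\s m+\frac{\lam(v)^2}{\lam(V)^2}n\Big)-g'(v)(a\chi m)_x\Big].
\end{align*}
By \eqref{near} and \eqref{Xb}, $|B|\le C_L\eps_1D+C_L\|f\|\sqrt D$. So $B=\mathcal R$, by Young's inequality.

Convexity of the pressure gives
\[
\big(\lam(V)^{-2}\big)'=\frac{p''(V)}{p'(V)^2}V'\ge cV'.
\]
Next, $(a\chi)'=\nu\rho+a\chi'$. On the support of $\rho$ we have $\lam(V)\le\lam(V(1))<\s$, by the normalization of the profile. Since $|mn|\le\lam(V)E$,
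\[
-\nu\rho\big(\s E+mn+g'(v)mm_x\big)\le-c\nu\rho m^2+C\nu\rho m_x^2 .
\]
Finally,
\[
Y'=\int\rho(m_x+f)-Y\int\rho v_x,\qquad \int\rho v_x=\int\rho V'-\int\rho'\phi\ge c,
\]
so that $\nu YY'\le-c\nu Y^2+C\nu\int\rho(m_x^2+f^2)$. As $\rho\le C\chi$, we can fix $\nu$ so small that the terms $C\nu\int\rho m_x^2$ are absorbed by half of $\int a\chi g'(v)m_x^2$.
\end{proof}

\subsection{Recovering the perturbation from the fluxes}

\begin{lemma}\label{lem-coer}
We have $\displaystyle\int_{I_2}V'(\phi^2+\psi^2)+\dot X^2\le CG+CL^{-1}D$.
\end{lemma}

\begin{proof}
We have $\dot X^2\le G$, and by \eqref{far} it suffices to consider $|\xi|\le L$. There $\chi=1$, so $m^2\le C(1+|\xi|)G$. Hence
\begin{equation}\label{mnG}
\int_{|\xi|\le L}V'(m^2+n^2)\le CG .
\end{equation}
By \eqref{ode} and Taylor's formula,
\[
\Theta_x=F(v)-F(V)+m-\frac n\s=\frac{F'(V)}{g'(V)}\Theta+m-\frac n\s+O(\Theta^2).
\]
The function $F(V)$ solves the corresponding homogeneous linear equation. So $\theta:=\Theta/F(V)$ satisfies
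\[
F(V)\theta_x=m-n/\s+O(\Theta^2).
\]
There is $\xi_*\in(1,2)$ at which $\phi=Y$, and so $\theta(\xi_*)^2\le CG$.

For $k,l>0$ and $w\in H^1(0,l)$, integration by parts and Young's inequality give the Hardy inequality
\[
\int_0^le^{-ks}w^2\,ds\le\frac2kw(0)^2+\frac4{k^2}\int_0^le^{-ks}(w')^2\,ds .
\]
We apply it to $\theta$ on each side of $\xi_*$, with $k=3k_\pm$. In view of \eqref{tail},
\begin{align*}
\int_{|\xi|\le L}F(V)\Theta^2&\le C\theta(\xi_*)^2+C\int_{|\xi|\le L}F(V)^3\theta_x^2\\
&\le CG+C\eps_1^2\int_{|\xi|\le L}F(V)\Theta^2 .
\end{align*}
The last term is absorbed. This bounds $\int_{|\xi|\le L}V'\phi^2$, and \eqref{mnG} gives the same bound for $\psi=m-\s\phi$.
\end{proof}

\subsection{Matching with the relative entropy}
The cut-offs in $\mathcal L$ and in $\int b\eta$ together produce the density
\[
\mathcal M:=-a\chi'\big(\s E+mn+g'(v)mm_x\big)-b'\big(\s\eta-P\psi+g'(v)\psi\psi_x\big),
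\]
which is supported in the two zones $L\le|\xi|\le2L$.

\begin{lemma}\label{lem-match}
If $L$ is large and $\eps_1$ is small, then $\mathcal M\le CL^{-1}(\phi_x^2+\psi_x^2)$.
\end{lemma}

\begin{proof}
Let $\lam_*=\lam(v_m)$ in the left zone and $\lam_*=\lam(v_+)$ in the right zone. Introduce the characteristic components
\[
\alpha=\phi+\psi/\lam_*,\qquad\beta=\phi-\psi/\lam_* .
\]
In each zone, $V'+|\lam(V)-\lam_*|\le C/L$. So \eqref{mn2} and \eqref{der} give
\[
n=\s\psi+\lam_*^2\phi+O\big(|\phi_x|+(\eps_1+L^{-1})|\phi|\big).
\]
Up to the same error,
\[
m+n/\lam_*=(\s+\lam_*)\alpha,\qquad m-n/\lam_*=(\s-\lam_*)\beta .
\]
It follows that
\begin{align*}
\s E+mn+g'(v)mm_x&=\tfrac14\big[(\s+\lam_*)^3\alpha^2+(\s-\lam_*)^3\beta^2\big]+O(e_*),\\
\s\eta-P\psi+g'(v)\psi\psi_x&=\tfrac14\lam_*^2\big[(\s+\lam_*)\alpha^2+(\s-\lam_*)\beta^2\big]+O(e_*),
\end{align*}
where
\[
e_*:=(\eps_1+L^{-1})(\phi^2+\psi^2)+(|\phi|+|\psi|)(|\phi_x|+|\psi_x|)+\phi_x^2 .
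\]

In the left zone, $a=1$ and $b'=-\chi'\le0$. Thus
\[
\mathcal M=-\frac{|\chi'|}4\Big[\s(\s+\lam_*)(\s+2\lam_*)\alpha^2+\s(\lam_*-\s)(2\lam_*-\s)\beta^2+O(e_*)\Big].
\]
Both coefficients are positive, because $\s<\lam_*$ by \eqref{lax}.

In the right zone, $a=1+\nu$ and $b'=-b_+\chi'\ge0$. Thus
\begin{align*}
\mathcal M=-\frac{|\chi'|}4\Big[&(\s+\lam_*)\big(b_+\lam_*^2-(1+\nu)(\s+\lam_*)^2\big)\alpha^2\\
&+(\s-\lam_*)\big(b_+\lam_*^2-(1+\nu)(\s-\lam_*)^2\big)\beta^2+O(e_*)\Big].
\end{align*}
Both coefficients are again positive, by $\s>\lam_*$ and the choice of $b_+$.

In both zones, Young's inequality therefore gives $\mathcal M\le C|\chi'|(\phi_x^2+\psi_x^2)$. Since $|\chi'|\le C/L$, the lemma follows.
\end{proof}

\section{Proof of Proposition \ref{prop-ap}}\label{sec-proof}

For $i\in\cS$, let $\mathcal L_i$, $G_i$ and $\mathcal M_i$ be the quantities of Section \ref{sec-flux}, reflected if $i=1$. Define a global weight $b(t,x)$ as the weight $b$ of the $i$-shock on $I_i$ for $i\in\cS$, and as $1$ elsewhere. The pieces fit together, because each equals $1$ near $I_0$. For a constant $\kappa>0$, set
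\[
\mathcal E:=\sum_{i\in\cS}\mathcal L_i+\int b\eta+\kappa\int(\eta+\eta^h).
\]
Each term is nonnegative, and $c\kappa N^2\le\mathcal E\le C_LN^2$ for $\kappa\le1$.

\medskip\noindent$\bullet$ {\bf The weighted relative entropy.}
We use \eqref{en}. By \eqref{der} and Young's inequality, its second line is at most
\[
C\int b\big[f^2+R_1^2+\varpi^2\phi^2+|\psi R_2|+|\phi|(|f|+|R_1|)\big]-\int b\,\wt v_t\,p(v|\wt v).
\]
The terms with $f$ are $O(\delta(N+\delta))$. On the half-line of a shock, $b$ vanishes for $|\xi|\le L$, so the other terms contribute at most $CD/L$, by Lemma \ref{lem-ref} and \eqref{far}. On the half-line of a rarefaction, the last term is nonpositive. What remains there and on $I_0$ is $O(\delta(N+\delta))$, since $t^{-2}N^2\le\delta N$. So the second line of \eqref{en} is at most $\mathcal R$.

The integrand in the first line of \eqref{en} is supported in the transition zones. For a 2-shock, its integral is
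\begin{multline*}
-\int b'\big(\s\eta-P\psi+g'(v)\psi\psi_x\big)\\
-\dot X_2\int b'\eta-\int b'\psi\big(\Theta_t-g'(v)\psi_x\big).
\end{multline*}
In these zones $|\Theta_t-g'(v)\psi_x|\le C|f|+CV'(|\dot X_2|+|\phi|)$. By \eqref{Xb}, \eqref{near} and \eqref{far}, the last two terms are of the form $\mathcal R$.

We add the estimate of Lemma \ref{lem-L} and then apply Lemma \ref{lem-match}:
\[
\frac d{dt}\Big(\sum_{i\in\cS}\mathcal L_i+\int b\eta\Big)
\le\sum_{i\in\cS}\Big(-cG_i+\int\mathcal M_i\Big)+\mathcal R
\le-c\sum_{i\in\cS}G_i+\mathcal R .
\]
By Lemma \ref{lem-coer}, the right side is at most $-c_1(G^S+|\dot X|^2)+\mathcal R$, where $c_1>0$ does not depend on $L$.

\medskip\noindent$\bullet$ {\bf Conclusion.}
The constants of Lemma \ref{lem-un} do not depend on $L$ either. Choose $\kappa\le1$ so that $\kappa$ times the constant $C$ of that lemma is at most $c_1/2$. Then, by \eqref{negl},
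\[
\mathcal E'+c_2D\le\big(CL^{-1}+C_L\eps_1\big)D+C_L\,\delta(N+\delta),
\]
with $c_2>0$ independent of $L$ and $\eps_1$. Fix $L$ large, and then $\eps_1$ small, so that $CL^{-1}+C_L\eps_1\le c_2/2$. Finally take $T_1\ge1$ with $|\s_i|T_1/2>2L+1$ for $i\in\cS$. This proves Proposition \ref{prop-ap}, and with it Theorem \ref{thm1}. \qed

\section{Large perturbations: proof of Theorem \ref{thm2}}\label{sec-large}

In this section $p(v)=v^{-\gamma}$ and $g(v)=\ln v$. A fixed translation in $t$ or $x$ changes a fan by $O(t^{-1/2})$ in $H^1$. Indeed, the difference and its $x$-derivative are $O(1/t)$ and are supported in a set of length $O(t)$.

\subsection{Large perturbations of a rarefaction}
The global bounds in the next lemma are of the type obtained in \cite{MN92,NYZ}, and rest on an argument of Kanel' \cite{Ka}. We need in addition the convergence in $L^2$.

\begin{lemma}\label{lem-large}
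Let $W_1$ be a rarefaction from $U_-$ to $U_m$, possibly constant. For every connection $A_0$ from $U_-$ to $U_m$, the strong solution $A$ with $A(0)=A_0$ is global. Its volume stays in a compact subset of $(0,\infty)$, and $\|A(t)-W_1(t)\|_{H^1}\to0$.
\end{lemma}

\begin{proof}
By a translation in time we may start at a large time $t_0$. Write $A=(v,u)$ and take $\wt U=\wt W_1$. Then $R_1=0$, $\|R_2\|\le Ct^{-9/8}$ and $0\le\wt v_t\le C/t$. In the following estimates the constants do not depend on bounds for $v$.

With $s=v/\wt v=e^\Theta$, Bernoulli's inequality gives
\[
\wt v^\gamma p(v|\wt v)=s^{-\gamma}-1+\gamma(s-1)\ge\gamma(s-1)^2/s .
\]
Since $\Theta_t=\psi_x/v-\wt v_t\phi/(v\wt v)$, we deduce that
\[
-\psi_x\Theta_t\le-\frac{\psi_x^2}{2v}+C\wt v_t^2\,p(v|\wt v).
\]
For $t_0$ large, \eqref{en} with $b=1$ then gives
\begin{equation}\label{L1}
\frac d{dt}\int\eta+\frac12\int\Big(\frac{\psi_x^2}v+\wt v_t\,p(v|\wt v)\Big)\le Ct^{-9/8}\|\psi\| .
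\end{equation}

Next let $\Gamma(\Theta):=\Theta+(e^{-\gamma\Theta}-1)/\gamma$. Since $\ln s\le s-1$, we have $0\le\Gamma\le Cp(v|\wt v)$. From $P=p(\wt v)(e^{-\gamma\Theta}-1)$ we get
\[
\int P_x\Theta_x=-\gamma\int p(v)\Theta_x^2+\int p(\wt v)_{xx}\,\Gamma(\Theta).
\]
Also $|p(\wt v)_{xx}|\le C\wt v_t$, by Lemma \ref{lem-R}. Hence \eqref{BD} gives
\begin{equation}\label{L2}
\frac d{dt}\int\eta^h+\gamma\int p(v)\Theta_x^2\le C\int\wt v_t\,p(v|\wt v)+Ct^{-9/8}\|\omega\| .
\end{equation}
By \eqref{L1}, \eqref{L2} and Gronwall's lemma, $\int(\eta+\eta^h)$ and the time integrals of all the dissipation terms are bounded, uniformly on the interval of existence. In particular $\|\Theta_x\|$ is bounded.

Since $Q(v|\wt v)=\wt v^{1-\gamma}Q(e^\Theta|1)$,
\[
\Big|\int_0^{\Theta(t,x)}Q(e^\theta|1)^{1/2}\,d\theta\Big|\le C\Big(\int Q(v|\wt v)\Big)^{1/2}\|\Theta_x\|\le C .
\]
As $Q(e^\theta|1)\ge c$ for $|\theta|\ge1$, the function $\Theta$ is bounded. So $v$ stays in a compact set, and the solution is global.

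Finally, the wave \eqref{ref} with $W_2\equiv U_m$ and $X=0$ differs from $\wt W_1$ by $O(t^{-2})$ in $H^1$, by Lemma \ref{lem-R}(3). Thus \eqref{fin} holds for it, and Proposition \ref{prop-conv} gives the convergence.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm2}}
Let $A$ and $B$ be the solutions with data $A_0$ and $B_0$. Lemma \ref{lem-large} applies to both. Choose a compact interval $K$ whose interior contains the closure of the set of all volumes taken by $A$, $B$ and $W_2$. Let $K'$ be given by Lemma \ref{lem-fin}, and let $\eps_0,T_0$ be given by Theorem \ref{thm1} for $K'$. Fix $T\ge T_0$ such that
\[
\|A(T)-W_1(T)\|+\|B(T)-U_+\|\le\eps_0/2 .
\]
With $\zeta_\pm(x)=\zeta(\pm x-\ell/2)$, define on $[0,T]$
\[
\wt U:=\zeta_-A(t,x+\ell)+(1-\zeta_--\zeta_+)W_2(t,x)+\zeta_+B(t,x-\ell).
\]
Then $\wt v\in K$, and $\|\wt v_t\|_{L^2_tL^\infty}$ is bounded independently of $\ell$.

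The residuals are supported in the two intervals $|x\pm\ell/2|\le1$. On each of them, the two solutions being glued tend to the same constant as $\ell\to\infty$, in all the norms that define a regular pair. Therefore $\|(R_1,R_2)\|_{L^2_tL^2}\to0$. In the same way, for $t=0$ and for $t=T$,
\[
\big\|\wt U(t)-W_2(t)-\big(A(t,\cdot+\ell)-U_m\big)-\big(B(t,\cdot-\ell)-U_+\big)\big\|_{H^1}\to0 .
\]
For $\ell$ large and $\eps_*$ small, we thus have $v_0\in K$, and Lemma \ref{lem-fin} applies on $[0,T]$. After increasing $\ell_0$ and decreasing $\eps_*$, it gives $v(T)\in K'$ and
\[
\|U(T)-W(T,\cdot\,;(-\ell,0))\|\le\eps_0 .
\]
Theorem \ref{thm1}, with $t_0=T$ and $y=(-\ell,0)$, now gives global existence and \eqref{conv}. We extend $X_2$ by $0$ to $[0,T]$. By the observation at the beginning of this section, $X_1=-\ell$ may be replaced by $0$. \qed

\begin{thebibliography}{99}

\bibitem{BC} P. Blochas and J. Cheng, Viscous destabilization for large shocks of conservation laws, preprint, 2025.

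\bibitem{Ch} L. Chang, Stability of a composite wave of two separate strong viscous shock waves for 1-D isentropic Navier--Stokes system, preprint, 2021.

\bibitem{Chen} L. Chen, Time-decay rates toward a rarefaction-contact-shock composite wave for the one-dimensional Navier--Stokes--Fourier equations, arXiv:2611.23912.

\bibitem{G} J. Goodman, Nonlinear asymptotic stability of viscous shock profiles for conservation laws, Arch. Ration. Mech. Anal. 95 (1986).

\bibitem{HK} S. Han and J. Kim, Time-asymptotic stability of generic Riemann solutions for viscous-dispersive heat-conducting compressible fluids, arXiv:2610.29859.

\bibitem{HH} L. He and F. Huang, Nonlinear stability of large amplitude viscous shock wave for general viscous gas, J. Differential Equations 269 (2020); arXiv:1910.08939.

\bibitem{HHLX} M. He, F. Huang, L. Liu and L. Xu, Time-decay rates toward rarefaction waves for the one-dimensional isentropic compressible Navier--Stokes equations, arXiv:2611.01956.

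\bibitem{Hoff} D. Hoff, Construction of solutions for compressible, isentropic Navier--Stokes equations in one space dimension with nonsmooth initial data, Proc. Roy. Soc. Edinburgh Sect. A 103 (1986).

\bibitem{HKLO} X. Huang, M.-J. Kang, H. Lee and H. Oh, Long-time dynamics toward a generic composite wave for the inflow problem of the Navier--Stokes--Fourier system, arXiv:2608.23186.

\bibitem{Ka} Ya. I. Kanel', On a model system of equations of one-dimensional gas motion, Differ. Uravn. 4 (1968).

\bibitem{KV} M.-J. Kang and A. F. Vasseur, Contraction property for large perturbations of shocks of the barotropic Navier--Stokes system, J. Eur. Math. Soc. 23 (2021).

\bibitem{KVW} M.-J. Kang, A. F. Vasseur and Y. Wang, Time-asymptotic stability of composite waves of viscous shock and rarefaction for barotropic Navier--Stokes equations, Adv. Math. 419 (2023), 108963; arXiv:2104.06590.

\bibitem{KVW2} M.-J. Kang, A. F. Vasseur and Y. Wang, Time-asymptotic stability of generic Riemann solutions for compressible Navier--Stokes--Fourier equations, Arch. Ration. Mech. Anal. (2025); arXiv:2306.05604.

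\bibitem{MZ} C. Mascia and K. Zumbrun, Stability of large-amplitude viscous shock profiles of hyperbolic-parabolic systems, Arch. Ration. Mech. Anal. 172 (2004).

\bibitem{MN85} A. Matsumura and K. Nishihara, On the stability of travelling wave solutions of a one-dimensional model system for compressible viscous gas, Japan J. Appl. Math. 2 (1985).

\bibitem{MN86} A. Matsumura and K. Nishihara, Asymptotics toward the rarefaction waves of the solutions of a one-dimensional model system for compressible viscous gas, Japan J. Appl. Math. 3 (1986).

\bibitem{MN92} A. Matsumura and K. Nishihara, Global stability of the rarefaction wave of a one-dimensional model system for compressible viscous gas, Comm. Math. Phys. 144 (1992).

\bibitem{MW} A. Matsumura and Y. Wang, Asymptotic stability of viscous shock wave for a one-dimensional isentropic model of viscous gas with density dependent viscosity, Methods Appl. Anal. 17 (2010).

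\bibitem{NYZ} K. Nishihara, T. Yang and H. Zhao, Nonlinear stability of strong rarefaction waves for compressible Navier--Stokes equations, SIAM J. Math. Anal. 35 (2004).

\bibitem{Solo} V. A. Solonnikov, The solvability of the initial-boundary value problem for the equations of motion of a viscous compressible fluid, Zap. Nauchn. Sem. LOMI 56 (1976).

\bibitem{VY} A. F. Vasseur and L. Yao, Nonlinear stability of viscous shock wave to one-dimensional compressible isentropic Navier--Stokes equations with density dependent viscous coefficient, Commun. Math. Sci. 14 (2016).

\bibitem{ZZ} L. Zhang and H. Zhao, Stability of viscous shock waves of the compressible Navier--Stokes system with large initial perturbations, arXiv:2611.29329.

\end{thebibliography}

\end{document}
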